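\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\let\epsilon\varepsilon
\let\phi\varphi
\def\N{\mathbb N}
\def\U{\mathcal U}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Renorming $c_0$]{An equivalent norm on $c_0$
with the fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\epsilon>0$ we construct a norm on the real or complex space
$c_0$ which is $(1+\epsilon)$-equivalent to the supremum norm and for
which every nonexpansive self-map of a nonempty closed bounded convex
set has a fixed point. This settles the question for $c_0$ that Lin
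answered for $\ell^1$ in 2008. In particular, a non-reflexive Banach
space with the fixed point property can have a separable dual, and so
need not contain $\ell^1$. As an application, a $c_0$-sum of
finite-dimensional $C^*$-algebras (or $JB^*$-triples) can be renormed to
have the fixed point property if and only if it is separable.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space has the fixed point property (FPP) if every nonexpansive
self-map of each of its nonempty closed bounded convex subsets has a
fixed point. Maurey \cite{Mau} proved that reflexive subspaces of
$L^1[0,1]$ have the FPP, and Dowling and Lennard \cite{DL} proved that
no other closed subspace does. Using a non-commutative
Kadec--Pe\l czy\'nski decomposition, Randrianantoanina \cite{Ran}
extended the negative result to all non-reflexive subspaces of duals of
$C^*$-algebras and of $JB^*$-triples. Non-reflexive spaces of compact
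operators on a Hilbert space fail the FPP as well \cite{DR}. In each case
the obstruction is an asymptotically isometric copy of $\ell^1$ or of
$c_0$.

Behind these results lies the question of how the FPP is related to
reflexivity. That reflexivity is sufficient was recently proved in
\cite{OAI}. For necessity the two test cases are $\ell^1$ and $c_0$: can
they be given equivalent norms with the FPP? (See \cite{DLT} for a
survey.) Lin \cite{Lin} found such a norm on $\ell^1$, and his example
has been developed in several directions; see for instance \cite{HJ}
and \cite{DJL}.

The case of $c_0$ has remained open, and much of the evidence pointed
towards a negative answer. Every renorming of $c_0$ fails the fixed point
property for asymptotically nonexpansive maps, and every renorming of
$c_0(I)$, with $I$ uncountable, fails the FPP \cite{DLT}. There are
renormings of $c_0$ without asymptotically isometric copies of $c_0$
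\cite{DJLT}, but a weaker condition already rules out the FPP \cite{ACM}.
The positive results known to us restrict either the maps or the sets.
Affine maps are considered in \cite{NM}. Weakly compact convex sets were
treated by Maurey \cite{Mau} for the supremum norm, and very recently by
Barroso \cite{Bar} for all equivalent norms.

We show here that the answer for $c_0$ is affirmative. Our main result,
Theorem~\ref{main}, says that an explicit norm on $c_0$, which can be
taken arbitrarily close to the supremum norm, has the FPP. The proof
uses neither \cite{OAI} nor \cite{Bar}. Its only non-elementary tool is
Ekeland's variational principle.

As in Lin's example, the norm is a supremum of seminorms with weights
tending to $1$. Here this construction is used twice, and the two layers
have opposite roles. The inner layer is a norm $q$ in which a vector
supported far out feels every fixed perturbation, and feels it through
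essentially one linear functional at each of a sequence of small scales.
The outer layer is flat: a vector supported far out does not feel a
fixed perturbation $v$ at all until $q(v)$ exceeds its size. Flatness
forces a nonexpansive map to act nonexpansively for $q$ on certain weak*
limits. The inner layer then forces this action to preserve directions.
This allows us to lower the ``height'' of an approximate fixed point
sequence faster than Ekeland's principle permits. Resolvents, which are
classical (see \cite{GK}) and are central in \cite{OAI} and \cite{Bar},
supply the approximate fixed points. The use of metric segments between
approximate fixed points goes back to Maurey.

In Section~2 we define the norm and record how it behaves along weak*
convergent sequences. Section~3 contains the key step, which is the
lowering of heights just described. The main theorem is proved in
Section~4, and Section~5 gives its consequences.

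Scalars may be real or complex. The symbol $\|\cdot\|$ always denotes the
supremum norm of $\ell^\infty=(\ell^1)^*$. We write $P_M$ for the
projection onto the first $M$ coordinates, $Q_M=I-P_M$, and
$$\beta(v)=\lim_M\|Q_Mv\|=\dist(v,c_0),\qquad v\in\ell^\infty .$$

\section{The norm}

Fix a sequence $(\phi_j)_j$ in the unit ball of $\ell^1$ which is norm
dense in that ball and in which every term occurs infinitely often. Put
$\delta_j=5^{-j^2}$. For $v\in\ell^\infty$ set
$$q(v)=\sup_j\big[(1-\delta_j^2)\|v\|+\delta_j|\phi_j(v)|\big].$$
This is a norm on $\ell^\infty$, and $\|v\|\le q(v)\le\frac65\|v\|$.
Enumerate the seminorms
$$v\mapsto(1-\delta_j^2)|v(i)|+\delta_j|\phi_j(v)|,\qquad i,j\in\N,$$
as a single sequence $(\pi_k)_k$. Each $\pi_k$ is weak* continuous, and
$q=\sup_k\pi_k$.

\begin{definition}\label{norm}
Let $0<\epsilon<1$ and $\epsilon_k=2^{-k}\epsilon$. For $x\in c_0$ we put
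$$\nn{x}=\sup_k\big[(1-\epsilon_k)\|x\|+\epsilon_k\pi_k(x)\big].$$
\end{definition}

Clearly this is a norm, and $\|x\|\le\nn x\le(1+\epsilon)\|x\|$. To
compute limits of the two norms, define, for $v\in\ell^\infty$ and
$t\ge0$,
\begin{align*}
A(v,t)&=t+\sup_k\epsilon_k\big(\pi_k(v)-t\big),\\
B(v,t)&=t+\sup_j\delta_j\big(|\phi_j(v)|-\delta_jt\big).
\end{align*}
Thus $\nn x=A(x,\|x\|)$ and $q(v)=B(v,\|v\|)$.

\medskip\noindent
{\bf Fact 1.} {\it The functions $A$ and $B$ are nondecreasing in $t$.
On bounded sets they are jointly continuous, for the weak* topology in
$v$. Moreover $A(v,t)\ge t$, with equality if and only if $q(v)\le t$.
Consequently, if $(x_n)_n$ is bounded in $c_0$, $v$ is its weak* limit
along an ultrafilter $\U$, and $t\ge 0$, then:
\begin{itemize}
\item[(a)] if $\lim_\U\|x_n\|\le t$ and $q(v)\le t$, then
$\lim_\U\nn{x_n}\le t$;
\item[(b)] if $\lim_\U\|x_n\|\ge t$ and $\lim_\U\nn{x_n}\le t$, then
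$q(v)\le t$.
\end{itemize}}

\begin{proof}
Monotonicity is clear. The terms under the two suprema are continuous,
and they tend to $0$ uniformly on bounded sets. Hence the suprema are
nonnegative and continuous on bounded sets. The first one vanishes
exactly when $\pi_k(v)\le t$ for all $k$. Finally
$\lim_\U\nn{x_n}=A(v,\lim_\U\|x_n\|)$, which gives (a) and (b).
\end{proof}

\begin{definition}
A bounded sequence $(z_n)_n$ in $c_0$ is {\em regular} if it converges
weak* to some $b\in\ell^\infty$, called its {\em limit}, and
$\lim_n\|Q_Mz_n\|$ exists for every $M$. Its {\em height} is
$$\rho=\lim_M\lim_n\|Q_Mz_n\|.$$
\end{definition}

Every bounded sequence has a regular subsequence. If $(z_n)_n$ is regular
and $m(n)\to\infty$, then $(z_{m(n)})_n$ is regular with the same limit
and height. We always have $\beta(b)\le\rho$.

\medskip\noindent
{\bf Fact 2.} {\it Let $(z_n)_n$ be regular, with limit $b$ and height
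$\rho$.
\begin{itemize}
\item[(a)] For $x\in c_0$ we have
$\lim_n\|x-z_n\|=\max(\|x-b\|,\rho)$.
\item[(b)] The limit $r(x)=\lim_n\nn{x-z_n}$ exists for every $x\in c_0$.
The function $r$ is convex and continuous, and
$r(x)\ge\max(\|x-b\|,\rho)$.
\item[(c)] Let $(x_n)_n$ be a bounded sequence in $c_0$ converging weak*
to $v$. If
$$q(v-b)\le\rho\qquad\text{and}\qquad
\lim_M\limsup_n\|Q_M(x_n-b)\|\le\rho,$$
then $r(x_n)\to\rho$.
\end{itemize}}

\begin{proof}
For (a), note that $\|x-z_n\|$ differs from
$\max(\|P_M(x-z_n)\|,\|Q_Mz_n\|)$ by at most $\|Q_Mx\|$. Let $n\to\infty$
and then $M\to\infty$. By Fact~1 it follows that
$$r(x)=A\big(x-b,\max(\|x-b\|,\rho)\big),$$
which gives (b). In (c) we have
$\lim_n\|P_M(x_n-b)\|\le q(v-b)\le\rho$ for every $M$. Hence
$\limsup_n\|x_n-b\|\le\rho$, and $r(x_n)\to A(v-b,\rho)=\rho$.
\end{proof}

We call $r$ the {\em radius function} of $(z_n)_n$. The next lemma shows
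that its infimum $\rho$ is approached in the convex hull of the sequence.

\begin{lemma}\label{averages}
Let $(z_n)_n$ be regular, with limit $b$, height $\rho$ and radius
function $r$. There are $y_n\in\conv\{z_m:m\ge n\}$ and numbers
$\theta_n(i)\in[0,1]$ such that
\begin{equation}\label{theta}
\lim_n\,\sup_i|y_n(i)-\theta_n(i)b(i)|=0.
\end{equation}
Moreover $y_n\to b$ weak*, $\limsup_n\|y_n-b\|\le\beta(b)$, and
$r(y_n)\to\rho$.
\end{lemma}

\begin{proof}
Given $n$, choose alternately indices $m_1,\dots,m_n\ge n$ and integers
$0=M_0<M_1<\dots<M_n$ such that
$$\|P_{M_{l-1}}(z_{m_l}-b)\|\le1/n,\qquad\|Q_{M_l}z_{m_l}\|\le1/n.$$
Let $y_n=\frac1n\sum_lz_{m_l}$. For each $i$, all the numbers
$z_{m_l}(i)$, with at most one exception, are within $1/n$ of $b(i)$ or
of $0$. This gives \eqref{theta}. Weak* convergence is clear. By
\eqref{theta}, $\limsup_n\|Q_M(y_n-b)\|\le\|Q_Mb\|$ for every $M$. The
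last two assertions follow from this and Fact~2(c).
\end{proof}

Such a sequence $(y_n)_n$ will be called a {\em sequence of averages} of
$(z_n)_n$.

\medskip

From now on, $C$ is a nonempty closed bounded convex subset of $c_0$,
$d$ is its $\nn\cdot$-diameter, and $T:C\to C$ is nonexpansive for
$\nn\cdot$. An {\em a.f.p.\ sequence} is a sequence $(z_n)_n$ in $C$ with
$\nn{Tz_n-z_n}\to0$. For $k\in\N$ and $x\in C$, the contraction principle
gives a unique $R_kx\in C$ with
$$R_kx=\tfrac1kx+(1-\tfrac1k)TR_kx.$$
It follows directly from this equation that the resolvent $R_k$ is
nonexpansive and that
\begin{equation}\label{res}
\nn{TR_kx-R_kx}\le d/k,\qquad\nn{R_kx-x}\le k\nn{Tx-x}.
\end{equation}
So $(R_kx_k)_k$ is an a.f.p.\ sequence for any choice of $x_k\in C$. If
$r$ is the radius function of a regular a.f.p.\ sequence, then
\begin{equation}\label{decr}
r(Tx)\le r(x),\qquad r(R_kx)\le r(x)\qquad(x\in C,\ k\in\N).
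\end{equation}

\begin{lemma}\label{reduction}
If $T$ has no fixed point, then $C$ has a nonempty closed convex
$T$-invariant subset in which the heights of all regular a.f.p.\
sequences are bounded away from $0$.
\end{lemma}

\begin{proof}
Suppose not. Let $C'$ be a nonempty closed convex invariant set and let
$\eta>0$. Choose a regular a.f.p.\ sequence in $C'$ of height less than
$\eta$, with radius function $r$. The set $\{x\in C':r(x)\le\eta\}$ is
nonempty by Lemma~\ref{averages}. It is closed, convex and invariant, and
has diameter at most $2\eta$. Repeating this, we get a decreasing
sequence of closed invariant sets whose diameters tend to $0$. Their
common point is fixed by $T$.
\end{proof}

\section{Preliminary Results}

Throughout this section we fix a regular a.f.p.\ sequence $(a_n)_n$ with
limit $a$, height $\sigma>0$ and radius function $r_a$. A sequence
$(x_n)_n$ in $C$ is called {\em central} if $r_a(x_n)\to\sigma$. Since
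$r_a\ge\sigma$ and $r_a$ is convex, convex combinations of central
sequences are central, and so is any sequence of averages of a regular
central sequence. By \eqref{decr}, applying resolvents to the terms of a
central sequence gives a central sequence.

Our goal is the following theorem, in which both layers of the norm are
used.

\begin{theorem}\label{key}
Let $(z_n)_n$ be a central regular a.f.p.\ sequence with limit $b$ and
height $\rho>0$. Assume that
$$q(b-a)<\sigma\qquad\text{and}\qquad\beta(b)=\rho.$$
Then there is $\alpha>0$ with the following property. For every $\eta>0$
there is a central regular a.f.p.\ sequence whose limit $b'$ and height
$\rho'$ satisfy
$$\|b'-b\|\le\alpha\rho,\qquad\rho'\le\rho-\tfrac34\alpha\rho+\eta.$$
\end{theorem}

Fix a free ultrafilter $\U$ on $\N$, and write $E_nv_n$ for the weak*
limit along $\U$ of a bounded sequence $(v_n)_n$ in $\ell^\infty$. In the
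next three lemmas, $S$ denotes any one of the resolvents $R_k$. The first
lemma exploits the flatness of the outer layer.

\begin{lemma}\label{outer}
Let $(x_n)_n$ and $(x_n')_n$ be central, and let $t>0$. If
$$\lim\nolimits_\U\|x_n-x_n'\|\le t\qquad\text{and}\qquad
q\big(E_n(x_n-x_n')\big)\le t,$$
then $q\big(E_n(Sx_n-Sx_n')\big)\le t$.
\end{lemma}

\begin{proof}
We join $x_n$ to $x_n'$ by a zigzag path whose steps are dominated by a
vector supported far out.

Let $L$ be an even positive integer, and define $w\in(0,1)$ by
$w\sigma=(1-w)t/L$. For $0\le l\le L$ put
$x_n^l=x_n+\frac lL(x_n'-x_n)$. Each $(x_n^l)_n$ is central. Choose
$M_n\ge n$ with $\|Q_{M_n}(x_n-x_n')\|\le1/n$. By Lemma~\ref{averages},
applied to $(a_n)_n$, there is $y_n\in C$ with
$$\|P_{M_n}(y_n-a)\|\le1/n,\qquad r_a(y_n)\le\sigma+1/n.$$
For even $l$ set $u_n^l=(1-w)x_n^l+wy_n$. Next, using Fact~2, choose
$a_n'=a_{m(n)}$ with $m(n)\ge n$ so large that
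\begin{align*}
\|P_{M_n}(a_n'-a)\|&\le1/n,&
\|y_n-a_n'\|&\le\sigma+2/n,\\
\nn{x_n^l-a_n'}&\le r_a(x_n^l)+1/n\ \ (\text{all }l),&
\|Su_n^l-a_n'\|&\ge\sigma-1/n\ \ (l\text{ even}).
\end{align*}
For odd $l$ set $u_n^l=(1-w)x_n^l+wa_n'$.

Let $l$ be even and $l'=l\pm1$, with $0\le l,l'\le L$. Then
$$u_n^l-u_n^{l'}=\pm\frac{1-w}L(x_n-x_n')+w(y_n-a_n').$$
The first summand is $o(1)$ beyond $M_n$, and the second is $o(1)$ up to
$M_n$. Hence $\lim_\U\|u_n^l-u_n^{l'}\|\le w\sigma$. The second summand
is weak* null, so we also have $q(E_n(u_n^l-u_n^{l'}))\le w\sigma$. By
Fact~1(a) and nonexpansiveness,
$$\lim\nolimits_\U\nn{Su_n^l-Su_n^{l'}}\le w\sigma.$$
On the other hand, \eqref{res} gives $\nn{Sa_n'-a_n'}\to0$, and so
$$\|Su_n^{l'}-a_n'\|\le(1-w)\nn{x_n^{l'}-a_n'}+o(1)\le(1-w)\sigma+o(1).$$
Since $\|Su_n^l-a_n'\|\ge\sigma-1/n$, it follows that
$$\lim\nolimits_\U\|Su_n^l-Su_n^{l'}\|\ge w\sigma.$$
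Now Fact~1(b) yields $q(E_n(Su_n^l-Su_n^{l'}))\le w\sigma$.

Adding over the $L$ steps, we get
$q(E_n(Su_n^0-Su_n^L))\le Lw\sigma\le t$. The points $Su_n^0$ and
$Su_n^L$ are within $wd$ of $Sx_n$ and $Sx_n'$ respectively. Therefore
$q(E_n(Sx_n-Sx_n'))\le t+3wd$. Since $w\to0$ as $L\to\infty$, the lemma
follows.
\end{proof}

For the rest of the section, $(z_n)_n$, $b$ and $\rho$ are as in
Theorem~\ref{key}, and $r$ is the radius function of $(z_n)_n$. Choose
$\alpha_0\in(0,1)$ such that
$$q(b-a)+\alpha_0\sup_{x\in C}q(x-b)\le\sigma.$$
For $0<\alpha\le\alpha_0$ and $x\in C$, define
$$G(\alpha,x)=E_n\,S\big(\alpha x+(1-\alpha)z_n\big)\in\ell^\infty .$$

\begin{lemma}\label{G}
Let $0<\alpha,\alpha'\le\alpha_0$ and $x,x'\in C$. Then:
\begin{itemize}
\item[(i)] the sequence $(\alpha x+(1-\alpha)z_n)_n$ is central;
\item[(ii)] $q\big(G(\alpha,x)-G(\alpha',x')\big)\le
q\big(\alpha(x-b)-\alpha'(x'-b)\big)$;
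\item[(iii)] $\|G(\alpha,x)-b\|\le\alpha r(x)$ and
$\|G(\alpha,x)-Sx\|\le(1-\alpha)r(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The sequence $x_n=\alpha x+(1-\alpha)z_n$ converges weak* to
$v=b+\alpha(x-b)$, and $q(v-a)\le\sigma$ by the choice of $\alpha_0$.
Since $\|z_n-a\|\le r_a(z_n)\to\sigma$, we have
$$\lim_M\limsup_n\|Q_M(x_n-a)\|\le\alpha\beta(a)+(1-\alpha)\sigma
\le\sigma.$$
So Fact~2(c) applies.

(ii) Let $x_n'=\alpha'x'+(1-\alpha')z_n$ and
$e=\alpha(x-b)-\alpha'(x'-b)$. Then
$$x_n-x_n'=(\alpha x-\alpha'x')-(\alpha-\alpha')z_n$$
converges weak* to $e$. By Fact~2(a), its norm tends to
$\max(\|e\|,|\alpha-\alpha'|\rho)$. This maximum equals $\|e\|$, because
$$\|e\|\ge\beta(e)=|\alpha-\alpha'|\beta(b)=|\alpha-\alpha'|\rho.$$
Hence Lemma~\ref{outer} applies with every $t>q(e)$.

(iii) We have $\nn{Sx_n-z_n}\le\alpha\nn{x-z_n}+o(1)$ and
$\nn{Sx_n-Sx}\le(1-\alpha)\nn{x-z_n}$. It remains to use the weak* lower
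semicontinuity of $\|\cdot\|$.
\end{proof}

We now turn to the inner layer. Let $(y_n)_n$ be a sequence of averages
of $(z_n)_n$, and fix $y\in C$ with $q(y-b)\le\frac43\rho$. Note that
$\|y-b\|\ge\beta(b)=\rho$. Call a pair $(\alpha,\gamma)$
{\em admissible} if $0<\alpha\le\alpha_0$ and
$0\le\gamma\le\frac34\alpha$. For such a pair put
$$p_n(\alpha,\gamma)=\frac\gamma\alpha\,y+
\Big(1-\frac\gamma\alpha\Big)y_n,\qquad
\Gamma(\alpha,\gamma)=E_n\,G\big(\alpha,p_n(\alpha,\gamma)\big).$$

\begin{lemma}\label{inner}
Let $(\alpha,\gamma)$ be admissible. Then
$\|\Gamma(\alpha,\gamma)-b\|\le\alpha\rho$. If
$\gamma\le\frac38\alpha_0$, then $\Gamma(\alpha,\gamma)-b$ is a scalar
multiple of $y-b$.
\end{lemma}

\begin{proof}
Write $p_n=p_n(\alpha,\gamma)$. Then $p_n-b$ converges weak* to
$\frac\gamma\alpha(y-b)$, whose $q$-norm is at most $\rho$. Also
$\lim_M\limsup_n\|Q_M(p_n-b)\|\le\beta(b)=\rho$. By Fact~2(c),
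$r(p_n)\to\rho$. The first assertion now follows from
Lemma~\ref{G}(iii).

Choose a norm one functional $h$ on $\ell^\infty$ which vanishes on $c_0$
and satisfies $h(b)=\beta(b)=\rho$. By Lemma~\ref{G}(iii),
$$\rho-\alpha r(p_n)\le\re h\big(G(\alpha,p_n)\big)\le(1-\alpha)r(p_n).$$
Therefore
\begin{equation}\label{tail}
\lim_n\re h\big(G(\alpha,p_n)\big)=(1-\alpha)\rho.
\end{equation}

Let $(\alpha',\gamma')$ be a second admissible pair, and put
$$t=|\alpha-\alpha'|\rho,\qquad v=(\gamma-\gamma')(y-b),\qquad
g=\Gamma(\alpha,\gamma)-\Gamma(\alpha',\gamma').$$

\medskip\noindent
{\it Claim: If $\|v\|\le t$, then for every $j$,}
\begin{equation}\label{compare}
\delta_j\big(|\phi_j(g)|-\delta_jt\big)\le
\sup_i\delta_i\big(|\phi_i(v)|-\delta_it\big).
\end{equation}

\medskip
To prove this, write $p_n'=p_n(\alpha',\gamma')$ and set
\begin{align*}
g_n&=G(\alpha,p_n)-G(\alpha',p_n'),\\
e_n&=\alpha(p_n-b)-\alpha'(p_n'-b)
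=v+\big[(\alpha-\alpha')-(\gamma-\gamma')\big](y_n-b).
\end{align*}
We have $E_ng_n=g$, and $\liminf_n\|g_n\|\ge t$ by \eqref{tail}. Also
$e_n\to v$ weak*. By \eqref{theta}, uniformly in $i$,
$$e_n(i)=(\gamma-\gamma')y(i)-
\big[\theta_n(i)(\gamma-\gamma')+(1-\theta_n(i))(\alpha-\alpha')\big]b(i)
+o(1).$$
Since $y\in c_0$ and $|\gamma-\gamma'|\rho\le\|v\|\le t$, this gives
$$\lim_M\limsup_n\|Q_Me_n\|\le
\max\big(|\gamma-\gamma'|,|\alpha-\alpha'|\big)\rho\le t.$$
As $\lim_n\|P_Me_n\|\le\|v\|\le t$ for every $M$, we conclude that
$\limsup_n\|e_n\|\le t$. By Fact~1 and Lemma~\ref{G}(ii),
$$B(g,t)\le\lim\nolimits_\U q(g_n)\le\lim\nolimits_\U q(e_n)\le B(v,t).$$
Subtracting $t$ proves the claim.

\medskip
First take $\gamma'=\gamma$. Then $v=0$, and \eqref{compare} gives
$|\phi_j(g)|\le\delta_jt$ for all $j$. Every term of the dense sequence
$(\phi_j)_j$ occurs infinitely often, so $g=0$. Thus
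$\Gamma(\alpha,\gamma)$ does not depend on $\alpha$, and we denote it by
$\Gamma(\gamma)$. Letting $\alpha\to0$ in the first assertion of the
lemma, we get $\Gamma(0)=b$.

Now let $\gamma,\gamma'\in[0,\frac38\alpha_0]$. We are free to choose
$\alpha$ and $\alpha'$ anywhere in $[\frac12\alpha_0,\alpha_0]$. Hence
\eqref{compare} holds, with $g=\Gamma(\gamma)-\Gamma(\gamma')$, for every
$t$ such that $\|v\|\le t\le\frac12\alpha_0\rho$.

Let $\kappa>0$, and let $\phi$ be a term of $(\phi_j)_j$ with
$|\phi(y-b)|\le\kappa$. Since $\delta_{j+1}/\delta_j\to0$, there is
$j\ge2$ such that $\phi_j=\phi$ and
$$\delta_j\|y-b\|\le\kappa\delta_{j-1},\qquad
\delta_{j+1}\|y-b\|\le\kappa\delta_j.$$
Put $\Delta=|\gamma-\gamma'|$ and $t=\kappa\Delta/\delta_j$, and assume
that $\Delta$ is so small that $t\le\frac12\alpha_0\rho$. We estimate the
terms on the right of \eqref{compare}.
\begin{itemize}
\item For $i<j$ we have $\delta_it\ge\delta_{j-1}t\ge\|v\|$, so the term
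is nonpositive. This also shows that $t\ge\|v\|$.
\item For $i=j$ we have $|\phi_j(v)|\le\kappa\Delta=\delta_jt$, so the
term is again nonpositive.
\item For $i>j$ the term is at most
$\delta_{j+1}\|v\|\le\delta_j\kappa\Delta$.
\end{itemize}
Thus \eqref{compare} yields
$$\big|\phi\big(\Gamma(\gamma)-\Gamma(\gamma')\big)\big|\le
2\kappa|\gamma-\gamma'|$$
whenever $|\gamma-\gamma'|$ is small enough. Summing over a fine
partition of $[0,\gamma]$, we obtain
$|\phi(\Gamma(\gamma)-b)|\le2\kappa\gamma$.

Since $\kappa$ is arbitrary and $(\phi_j)_j$ is dense in the unit ball,
every element of $\ell^1$ which annihilates $y-b$ also annihilates
$\Gamma(\gamma)-b$. So $\Gamma(\gamma)-b$ is a multiple of $y-b$.
\end{proof}

\medskip\noindent
{\bf Proof of Theorem~\ref{key}.}
Set $\alpha=\frac12\alpha_0$ and $\gamma=\frac34\alpha$, and let
$\eta>0$. By Lemma~\ref{averages} and the inequality
$q\le\frac65\|\cdot\|$, we can choose $y\in C$ with
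$$r(y)\le\rho+\eta,\qquad q(y-b)\le\tfrac43\rho.$$
Put
$$x_{n,m}=\alpha p_n(\alpha,\gamma)+(1-\alpha)z_m
=\gamma y+(\alpha-\gamma)y_n+(1-\alpha)z_m.$$
Lemma~\ref{inner}, applied to $S=R_k$, gives scalars $\lambda_k$ such
that
$$\Gamma_k:=E_nE_m\,R_kx_{n,m}=b+\lambda_k(y-b),\qquad
\|\Gamma_k-b\|\le\alpha\rho.$$
Since $y_n\in\conv\{z_m:m\ge n\}$, we have
$\limsup_n\nn{y_n-y}\le r(y)$. Writing $s=(1-\gamma)r(y)$, we deduce that
\begin{equation}\label{far}
\limsup_{n,m\to\infty}\|R_kx_{n,m}-R_ky\|\le
\limsup_{n,m\to\infty}\nn{x_{n,m}-y}\le s.
\end{equation}
In particular $\|\Gamma_k-R_ky\|\le s$, and hence $\beta(\Gamma_k)\le s$.

For each $k$ choose $M_k\ge k$ with $\|Q_{M_k}R_ky\|\le1/k$. By the
definition of $\Gamma_k$, \eqref{far}, Lemma~\ref{G}(i) and \eqref{decr},
we can choose first $n$ and then $m$ so that $z_k'=R_kx_{n,m}$ satisfies
$$\|P_{M_k}(z_k'-\Gamma_k)\|\le\frac1k,\qquad
\|Q_{M_k}z_k'\|\le s+\frac2k,\qquad r_a(z_k')\le\sigma+\frac1k.$$
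Then $(z_k')_k$ is a central a.f.p.\ sequence.

The points $\Gamma_k$ lie in a bounded subset of a one-dimensional affine
subspace. After passing to a subsequence, we may therefore assume that
they converge {\em in norm} to some $b'$, and that $(z_k')_k$ is regular.
Its limit is $b'$, and we have $\|b'-b\|\le\alpha\rho$ and
$\beta(b')\le s$. For every $M$,
$$\lim_k\|Q_Mz_k'\|\le\max(\|Q_Mb'\|,s).$$
So the height of $(z_k')_k$ is at most
$s\le\rho-\frac34\alpha\rho+\eta$. \qed

\section{Main Result}

\begin{theorem}\label{main}
Let $0<\epsilon<1$. The norm $\nn\cdot$ of Definition~\ref{norm}
satisfies
$$\|x\|\le\nn x\le(1+\epsilon)\|x\|,\qquad x\in c_0,$$
and $(c_0,\nn\cdot)$ has the fixed point property.
\end{theorem}

We argue by contradiction and assume that $T:C\to C$ has no fixed point.
By Lemma~\ref{reduction}, we may assume that the infimum $\rho_0$ of the
heights of regular a.f.p.\ sequences in $C$ is positive. We must produce
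sequences $(a_n)_n$ and $(z_n)_n$ to which Theorem~\ref{key} applies. The
first lemma provides $(a_n)_n$, together with a starting point for a
minimization.

\begin{lemma}\label{anchor}
There are regular a.f.p.\ sequences $(a_n)_n$, with limit $a$ and height
$\sigma$, and $(u_n)_n$, with limit $b_1$ and height $\rho_1$, such that
$(u_n)_n$ is central with respect to $(a_n)_n$ and
$$\|b_1-a\|+\tfrac32(\rho_1-\rho_0)\le\tfrac45\sigma.$$
\end{lemma}

\begin{proof}
Let $w=1/40$. Choose a regular a.f.p.\ sequence $(c_n)_n$ whose height
$\tau$ satisfies $(1-w)\tau\le\rho_0$, and let $c$ be its limit. Let
$(y_n)_n$ be a sequence of averages of $(c_n)_n$, and put $u_n=R_ny_n$.
By Lemma~\ref{averages}, Fact~2 and \eqref{res}, we can choose
$c_n'=c_{m(n)}$ with $m(n)\ge n$ so that
$$\nn{y_n-c_n'}\le\tau+o(1),\qquad\nn{R_nc_n'-c_n'}=o(1),\qquad
\|u_n-c_n'\|\ge\tau-o(1).$$
Define $a_n=R_n\big((1-w)y_n+wc_n'\big)$. After passing to a subsequence,
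both a.f.p.\ sequences $(a_n)_n$ and $(u_n)_n$ are regular. By
nonexpansiveness,
\begin{equation}\label{two}
\nn{a_n-u_n}\le w\tau+o(1),\qquad\nn{a_n-c_n'}\le(1-w)\tau+o(1).
\end{equation}
The first estimate implies that $\|a_n-c_n'\|\ge(1-w)\tau-o(1)$. Together
with the second estimate and Fact~1(b), this gives
$$q(a-c)\le(1-w)\tau\le\rho_0\le\sigma.$$
By \eqref{theta} and the convexity of the modulus,
$$\limsup_n\|Q_M(y_n-a)\|\le\max(\|Q_Ma\|,\|c-a\|).$$
As $M\to\infty$, the right side has limit at most $\sigma$. So $(y_n)_n$
is central by Fact~2(c), and hence so is $(u_n)_n$.

From \eqref{two} we also get $\|b_1-a\|\le w\tau$,
$\rho_1\le\sigma+w\tau$ and $\sigma\le2\tau$. Therefore
\begin{align*}
\|b_1-a\|+\tfrac32(\rho_1-\rho_0)
&\le w\tau+\tfrac32\big(\sigma+w\tau-(1-w)\tau\big)\\
&=\tfrac32\sigma-\big(\tfrac32-4w\big)\tau
\le\big(\tfrac34+2w\big)\sigma=\tfrac45\sigma.\qedhere
\end{align*}
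\end{proof}

From now on, centrality refers to this sequence $(a_n)_n$. For
$v\in\ell^\infty$, let $f(v)$ be the infimum of the heights of the
central regular a.f.p.\ sequences with limit $v$. If there is no such
sequence, put $f(v)=\infty$. Thus $f(v)\ge\max(\rho_0,\beta(v))$ and
$f(b_1)\le\rho_1$.

\begin{lemma}\label{lsc}
The function $f$ is lower semicontinuous for the norm topology of
$\ell^\infty$. The infimum defining $f(v)$ is attained whenever it is
finite.
\end{lemma}

\begin{proof}
Suppose that $\|v_k-v\|\to0$ and that $f(v_k)<t_k$, where
$t_k\to t<\infty$. It is enough to find a central regular a.f.p.\
sequence with limit $v$ and height at most $t$.

For each $k$, take such a sequence with limit $v_k$ and height less than
$t_k$. We can choose $M_k\ge k$, and then a term $x_k$ of that sequence,
so that
\begin{gather*}
\|P_{M_k}(x_k-v_k)\|\le1/k,\qquad\|Q_{M_k}x_k\|\le t_k,\\
\nn{Tx_k-x_k}\le1/k,\qquad r_a(x_k)\le\sigma+1/k.
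\end{gather*}
Any regular subsequence of $(x_k)_k$ is a central a.f.p.\ sequence with
limit $v$ and height at most $\max(\beta(v),t)$. Finally
$\beta(v)=\lim_k\beta(v_k)\le t$.
\end{proof}

\medskip\noindent
{\bf Proof of Theorem~\ref{main}.}
The function $f$ is lower semicontinuous and bounded below on a Banach
space, and $f(b_1)<\infty$. By Ekeland's variational principle
\cite{Ek}, there is $b\in\ell^\infty$ such that
$f(b)+\frac23\|b-b_1\|\le f(b_1)$ and
\begin{equation}\label{ekeland}
f(v)+\tfrac23\|v-b\|\ge f(b)\qquad\text{for all }v\in\ell^\infty.
\end{equation}
The first inequality gives $\|b-b_1\|\le\frac32(\rho_1-\rho_0)$. By
Lemma~\ref{anchor},
$$q(b-a)\le\tfrac65\|b-a\|\le\tfrac{24}{25}\sigma<\sigma.$$
By Lemma~\ref{lsc}, there is a central regular a.f.p.\ sequence
$(z_n)_n$ with limit $b$ and height $\rho=f(b)>0$.

\medskip\noindent
{\it Claim: $\beta(b)=\rho$.}

\medskip
Assume that $\beta(b)<\rho$, and define $\delta\in(0,\frac12]$ by
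$2\delta\rho=\rho-\beta(b)$. Let $(y_n)_n$ be a sequence of averages of
$(z_n)_n$. Choose $M_n\ge n$ with $\|Q_{M_n}R_ny_n\|\le1/n$. Then choose
$m(n)\ge n$ so large that
\begin{gather*}
\|P_{M_n}(z_{m(n)}-b)\|=o(1),\qquad\nn{R_nz_{m(n)}-z_{m(n)}}=o(1),\\
\nn{y_n-z_{m(n)}}\le\rho+o(1).
\end{gather*}
The points $z_n'=R_n\big((1-\delta)z_{m(n)}+\delta y_n\big)$ form a
central a.f.p.\ sequence, and
$$\|z_n'-z_{m(n)}\|\le\delta\rho+o(1),\qquad
\|z_n'-R_ny_n\|\le(1-\delta)\rho+o(1).$$
Hence
$$\|P_{M_n}(z_n'-b)\|\le\delta\rho+o(1),\qquad
\|Q_{M_n}z_n'\|\le(1-\delta)\rho+o(1).$$
A regular subsequence of $(z_n')_n$ therefore has a limit $b'$ with
$\|b'-b\|\le\delta\rho$, and its height is at most
$$\max\big(\beta(b)+\delta\rho,\,(1-\delta)\rho\big)=\rho-\delta\rho.$$
Thus $f(b')+\frac23\|b'-b\|\le\rho-\frac13\delta\rho$, contrary to
\eqref{ekeland}. This proves the claim.

\medskip
All the hypotheses of Theorem~\ref{key} now hold. Let $\alpha$ be the
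number given by that theorem, and take $0<\eta<\alpha\rho/12$. We obtain
$b'\in\ell^\infty$ with
$$f(b')+\tfrac23\|b'-b\|\le
\rho-\tfrac34\alpha\rho+\eta+\tfrac23\alpha\rho<\rho.$$
This contradicts \eqref{ekeland}. Hence $T$ has a fixed point. \qed

\section{Applications}

The FPP passes to closed subspaces, so Theorem~\ref{main} has the
following immediate consequence.

\begin{corollary}\label{sub}
Every Banach space isomorphic to a subspace of $c_0$ has an equivalent
norm with the FPP. In particular, there is a non-reflexive Banach space
with the FPP which has a separable dual, contains no copy of $\ell^1$,
and has no infinite-dimensional reflexive subspace.
\end{corollary}

Every infinite-dimensional $C^*$-algebra contains an isometric copy of
$c_0$, and so fails the FPP in its own norm. By \cite{Ran}, so does its
dual. Lin's theorem shows that the failure for the dual can sometimes be
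removed by renorming. The same is now seen to be true for the algebra.

\begin{corollary}
Let $\mathcal A$ be the $c_0$-sum of a family $(\mathcal A_i)_{i\in I}$
of nonzero finite-dimensional $C^*$-algebras or $JB^*$-triples. The
following are equivalent:
\begin{itemize}
\item[(i)] $\mathcal A$ is separable;
\item[(ii)] $\mathcal A$ has an equivalent norm with the FPP;
\item[(iii)] for every $\epsilon>0$, $\mathcal A$ has a
$(1+\epsilon)$-equivalent norm with the FPP.
\end{itemize}
\end{corollary}

\begin{proof}
A finite-dimensional space embeds, with distortion as close to $1$ as we
wish, into some $\ell^\infty_n$. If $I$ is countable, then $\mathcal A$
therefore embeds into $c_0$ with distortion arbitrarily close to $1$, and
(iii) follows from Theorem~\ref{main}. If $I$ is uncountable, then
$\mathcal A$ contains $c_0(I)$, which fails the FPP in every equivalent
norm \cite{DLT}. So (ii) implies (i).
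\end{proof}

Corollary~\ref{sub} also applies to $C(K)$ whenever $K$ is a countable
compact space of finite Cantor--Bendixson height, since such a space is
finite-dimensional or isomorphic to $c_0$ \cite{BP}.

Our last application concerns families of maps. Bruck
\cite[Theorem~1]{Br} proved the following. Let $C$ be a nonempty closed
bounded convex separable set such that every nonempty closed convex
subset of $C$ has the fixed point property for nonexpansive maps. Then
the common fixed points of any commuting family of nonexpansive self-maps
of $C$ form a nonempty nonexpansive retract of $C$. Theorem~\ref{main}
supplies this hypothesis.

\begin{corollary}
Let $C$ be a nonempty closed bounded convex subset of $(c_0,\nn\cdot)$.
Every commuting family of nonexpansive self-maps of $C$ has a common
fixed point, and the set of these points is a nonexpansive retract of
$C$.
\end{corollary}

\begin{remark}
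By the results of \cite{DLT} recalled in the introduction,
Theorem~\ref{main} extends neither to asymptotically nonexpansive maps
nor to non-separable spaces $c_0(I)$. Our proof depends on the maximum
formula in Fact~2(a). It does not decide whether $C[0,1]$, or the algebra
of compact operators on $\ell^2$, can be renormed to have the FPP.
\end{remark}

\end{document}
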